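# Quantum variance and quantum fluctuations in a single eigenspace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the quantum variance of the Hecke eigenbasis within almost every individual Laplace eigenspace, on the quotients of the sphere attached to definite quaternion algebras. We also determine the limiting distribution of the normalized matrix elements. It is the point mass at zero, even when the variance is positive. The proof expresses the variance exactly through orthogonal polynomials and then amplifies the Eisenstein spectrum.

## 1. Introduction

### 1.1. Overview

Let $f$ be an $L^2$-normalized eigenfunction of frequency $T$ on a surface, and let $\Psi$ be an observable of mean zero. When eigenfunctions behave randomly, the matrix element $\mu_f(\Psi)=\int\Psi|f|^2$ should have size $T^{-1/2}$. Two finer predictions come from physics [FP, E+]. The numbers $T^{1/2}\mu_f(\Psi)$ should have a limiting variance in narrow spectral windows, and their distribution should be Gaussian.

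For Hecke eigenforms on the modular surface, the variance was computed by Luo–Sarnak, Zhao and Sarnak–Zhao [LS2, Zh, SZ]. Nelson [N1, N2] treated compact quaternionic quotients using the theta correspondence. These results concern long families. For windows of length $T^{1/3}$, sharp upper bounds are due to Luo–Sarnak and Jung [LS1, J]. The shortest length now known is $T^{1/5}$ [KY, WWZ].

On the sphere, the natural window is a single eigenspace, corresponding to length one. Its Hecke basis was studied by Böcherer–Sarnak–Schulze-Pillot [BSS]. Brooks–Le Masson–Lindenstrauss [BLL] proved quantum ergodicity in each eigenspace, with a logarithmic rate.

This article settles both questions for almost every eigenspace. The variance converges to an explicit central $L$-value, and the Gaussian law fails.

### 1.2. Statement of main results

Let $B$ be a definite quaternion algebra over $\mathbb Q$ of discriminant $D$. Its maximal orders give a finite union $\mathbf Y$ of finite quotients of $S^2$, equipped with a probability measure and Hecke operators $T_n$ (§2.1). For $D=2$, this is the round sphere modulo the tetrahedral group.

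Let $\mathcal B_\ell$ be the real orthonormal Hecke basis of the eigenspace with eigenvalue $\ell(\ell+1)$. It is unique up to signs and has $\asymp\ell$ elements for large $\ell$. Write
$$T_nf=\sqrt n\,\lambda_f(n)f,\qquad \mu_f(\Psi)=\int_{\mathbf Y}\Psi f^2 .$$

Call a nonconstant $\Psi\in\mathcal B_w$ *admissible* if $w$ is even and $T_p\Psi=\Psi$ for all $p\mid D$. For such $\Psi$ put
$$V(\Psi)=2^{\omega(D)}P_w(0)^2\,L^{(D)}(\tfrac12,\Psi)\prod_{p\nmid D}\Big(1-\frac{\lambda_\Psi(p)}{\sqrt p\,(p+1)}\Big).$$
Here $P_w$ is the Legendre polynomial, $\omega(D)$ counts the primes dividing $D$, and the superscript removes their Euler factors. For every other nonconstant $\Psi\in\mathcal B_w$, symmetry forces $\mu_f(\Psi)=0$, and we put $V(\Psi)=0$.

**Theorem 1 (Variance).** *There are an absolute constant $\eta>0$ and a set $\mathcal G$ of degrees, depending only on $D$, such that*
$$\#\{\ell\le K:\ell\notin\mathcal G\}\ll K^{9/10}$$
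*and, for every nonconstant $\Psi\in\bigcup_w\mathcal B_w$ and every $\ell\in\mathcal G$,*
$$\sum_{f\in\mathcal B_\ell}\mu_f(\Psi)^2=V(\Psi)+O_\Psi(\ell^{-\eta}).$$

**Theorem 2 (Distribution).** *Fix distinct nonconstant $\Psi,\Psi'\in\bigcup_w\mathcal B_w$, and let $\ell\to\infty$ in $\mathcal G$.*

1. ***Degeneration.** For fixed $0<q<2$,*
$$\frac1{|\mathcal B_\ell|}\sum_{f\in\mathcal B_\ell}\big|\sqrt\ell\,\mu_f(\Psi)\big|^q\ll(\log\ell)^{q(q-2)/8+\varepsilon}.$$
2. ***Log-normal upper bound.** For fixed $v\in\mathbb R$, the proportion of $f\in\mathcal B_\ell$ with*
$$\big|\sqrt\ell\,\mu_f(\Psi)\big|\ge(\log\ell)^{-1/4}\exp\big(\tfrac v2\sqrt{\log\log\ell}\big)$$
*is at most $(2\pi)^{-1/2}\int_v^\infty e^{-x^2/2}dx+o(1)$.*
3. ***Absolute decorrelation.***
$$\sum_{f\in\mathcal B_\ell}|\mu_f(\Psi)\mu_f(\Psi')|\ll(\log\ell)^{-1/4+\varepsilon}.$$

Consequently, for a finite real combination $\Psi=\sum c_i\Psi_i$ of nonconstant eigenfunctions, $\sum_f\mu_f(\Psi)^2$ tends to $\sum c_i^2V(\Psi_i)$, while $\sqrt\ell\,\mu_f(\Psi)$ tends to zero in probability. The variance is carried by a vanishing proportion of the basis.

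Part 3 shows that different Hecke observables fluctuate on essentially disjoint sets of eigenfunctions. The limiting form is therefore diagonal even without the cancellation of signs detected in [LS2, N1].

Both theorems follow from a twisted formula. Put $\iota_f=L^{(D)}(1,\operatorname{ad}f)$. For admissible $\Psi$ and $(r,D)=1$, set
$$W_\ell(r)=\sum_{f\in\mathcal B_\ell}\iota_f\lambda_f(r^2)\mu_f(\Psi)^2,\qquad M(r)=\sum_{\substack{e\mid r\\ e\text{ squarefree}}}\frac{\lambda_\Psi(r/e)}{\sqrt{re}},$$
and $W=2^{\omega(D)}\zeta^{(D)}(2)P_w(0)^2L^{(D)}(\tfrac12,\Psi)$.

**Theorem 3 (Twisted variance).** *There is an absolute constant $A$ such that*
$$\sum_{K\le\ell\le2K}|W_\ell(r)-W\,M(r)|^2\ll_{\Psi,\varepsilon}r^AK^{27/32+\varepsilon}.$$

### 1.3. Application to moments of $L$-functions

The triple product formula [BSS], which we do not use in the proofs, gives for admissible $\Psi$
$$\iota_f\,\mu_f(\Psi)^2=\frac{c_\Psi+o(1)}{\ell}\,L(\tfrac12,\Psi)\,\frac{L(\frac12,\operatorname{ad}f\times\Psi)}{L(1,\operatorname{ad}f)},\qquad c_\Psi>0 .$$
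When $L(\frac12,\Psi)\neq0$, Theorem 3 thus evaluates the twisted first moment of these degree six $L$-functions in almost every single weight $2\ell+2$.

We do not remove the exceptional degrees. A twisted asymptotic with a power saving for *every* $\ell$ would give, by amplification, subconvexity for $L(\frac12,\operatorname{ad}f\times\Psi)$ in the weight of $f$, which is open. We also do not treat indefinite algebras, or prove lower bounds matching Theorem 2.

### 1.4. Method

We begin as Nelson does [N1]. The variance is the norm of a product of a unary and a ternary theta series, here a Rankin–Cohen bracket. By Poisson summation, the square of the unary series involves only Eisenstein series. Two further steps isolate one eigenspace.

First, we compute the norm of the bracket exactly. Its deviation from the main term is a coefficient of a *fixed* Rankin–Selberg integral with respect to the continuous Hahn polynomials. Bessel's inequality then converts the mean square over $\ell\asymp K$ into a mean square on the critical line up to height $K$. These polynomials also occur in the conformal bootstrap [GKSS]; see [KMP] for its automorphic form.

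Second, we bound that mean square. The argument of Bernstein–Reznikov [BR] gives $K^2$, which allows errors as large as the main term. We save a power by amplification, as in [V2, MV]. The new point is that one amplifier serves nearly the whole Eisenstein spectrum, because the eigenvalue of the normalized operator $T(p^2)$ there has average $1$ over $p$. The same bias underlies [V1].

The weights $\iota_f$ are removed as in [SZ]. Theorem 2 then follows by the method of Radziwiłł–Soundararajan [RS]. Its exponents are those predicted by the Keating–Snaith conjectures. Analogues of part 3 for other families appear, under GRH, in [BB, HL].

## 2. Preliminaries

### 2.1. The quotient and its eigenfunctions

Let $R_1,\dots,R_H$ be the left orders of representatives for the right ideal classes of a maximal order. Put $e_i=\frac12\#R_i^\times$ and $\mathfrak m=\sum_i1/e_i=\frac1{12}\prod_{p\mid D}(p-1)$. Let $S^2$ be the unit sphere in the trace zero part of $B\otimes\mathbb R$, with its probability measure. Then
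$$\mathbf Y=\bigsqcup_iR_i^\times\backslash S^2,\qquad \int_{\mathbf Y}\Psi=\mathfrak m^{-1}\sum_ie_i^{-1}\int_{S^2}\Psi_i .$$
The $T_n$ are the Brandt operators. For $p\mid D$ they come from involutions of $\mathbf Y$. The addition theorem for spherical harmonics gives
$$\sum_{f\in\mathcal B_\ell}\sqrt n\,\lambda_f(n)f_i(x)^2=\frac{(2\ell+1)\mathfrak m}2\sum_{\substack{\alpha\in R_i\\ \operatorname{nr}\alpha=n}}P_\ell(\langle x,\alpha x\alpha^{-1}\rangle).\tag{2.1}$$
By Eichler [Ei], for $\ell\ge1$ the series $\Phi_f(z)=\sum\lambda_f(n)n^{\ell+1/2}e(nz)$ are the distinct normalized newforms of weight $k=2\ell+2$ and level $D$. We use Deligne's bound $|\lambda_f(p)|\le2$ freely.

### 2.2. Conventions on modular forms

Write $z=x+iy$. Means and Petersson products are taken with respect to probability measures on congruence quotients. For weight $\kappa$, put $\|h\|_\infty=\sup y^{\kappa/2}|h|$.

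Metaplectic lifts of elements of $\mathrm{SL}_2(\mathbb Q)$ act by the slash operator, preserving both norms. For upper triangular elements with positive diagonal we take the positive square root. *Level $N$*, where $4\mid N$, means invariance under $\Gamma(N)$ with the theta multiplier.

For cusp forms $h_i=\sum_{n\in\mathbb Q_{>0}}a_i(n)e(nz)$, the Rankin–Selberg method gives
$$\langle h_1,h_2\rangle=\frac{\Gamma(\kappa)}{(4\pi)^\kappa}\lim_{T\to\infty}\frac1T\sum_{n\le T}a_1(n)\overline{a_2(n)}\,n^{1-\kappa}.\tag{2.2}$$
In particular,
$$\|\Phi_f\|^2=\frac{\Gamma(k)}{(4\pi)^k}\cdot\frac{\iota_f}{\zeta^{(D)}(2)\prod_{p\mid D}(1+1/p)}.\tag{2.3}$$

An *elementary theta series of modulus $N$* is $\theta=\sum_{m\in\mathbb Q}\chi(m)e(m^2z)$, where $\chi$ is even, supported on $N^{-1}\mathbb Z$, periodic modulo $N$, and bounded by $N$. For two such series one has [N3]
$$\langle\theta_1,\theta_2\rangle=\lim_{T\to\infty}\frac1T\sum_{0\le m<T}\chi_1(m)\overline{\chi_2(m)}.\tag{2.4}$$

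Call a cusp form $h$ of level $N$ *tempered* if
$$|\langle h|\gamma,h\rangle|\le \mathrm d(r^2)\,r^{-1}\|h\|^2\tag{2.5}$$
whenever $\gamma\in\mathrm{SL}_2(\mathbb Q)$, all prime factors of $r$ are $1\bmod N$, and $r\gamma$ is a primitive integral matrix congruent to $1\bmod N$. Here $\mathrm d$ is the divisor function.

### 2.3. Brackets

Let $\rho\ge1$ and $\nu\ge0$ be integers, and put $\kappa=\rho+\frac12$ and $k=2\nu+\rho+1$. Let $C=C^{(\rho)}_{2\nu}$ be the Gegenbauer polynomial, so that $C(1)=(2\rho)_{2\nu}/(2\nu)!$. Set
$$p(m,n)=(m^2+n)^\nu\,C\big(m/\sqrt{m^2+n}\big).$$
For an elementary theta series $\theta$ and a cusp form $h$ of weight $\kappa$, define
$$[\theta,h]_\nu=\sum_{m,n}\chi(m)a(n)\,p(m,n)\,e((m^2+n)z).$$
This is a constant multiple of the Rankin–Cohen bracket [EZ, §3]. It has weight $k$, commutes with the slash operators, and is a linear combination of products of Maass derivatives of $\theta$ and $h$. We need the constants
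$$\mathfrak h_\nu=\int_0^\pi C(\cos\vartheta)^2\sin^{2\rho}\vartheta\,d\vartheta=\frac{\sqrt\pi\,\Gamma(\kappa)C(1)}{(k-1)\Gamma(\rho)},\qquad \mathfrak n_\nu=\frac{2\mathfrak h_\nu\Gamma(k)(4\pi)^{\kappa-k}}{\Gamma(\kappa)}.$$

## 3. Theta functions attached to an observable

Fix an admissible $\Psi\in\mathcal B_w$ and put $\kappa=w+\frac32$. Extend each $\Psi_i$ to a harmonic polynomial, homogeneous of degree $w$. With $S_i=\{\alpha-\frac12\operatorname{tr}\alpha:\alpha\in R_i\}$, we have
$$R_i=\{m+\beta:\ m\in\tfrac12\mathbb Z,\ \beta\in S_i,\ m^2+\operatorname{nr}\beta\in\mathbb Z\}.\tag{3.1}$$
For $j=0,1$ define
$$a(n)=\mathfrak m^{-1}\sum_ie_i^{-1}\sum_{\substack{\beta\in S_i\\ \operatorname{nr}\beta=n}}\Psi_i(\beta),\qquad \theta_j=\sum_{m\in j/2+\mathbb Z}e(m^2z),\qquad h_j=\sum_{n\in-j/4+\mathbb Z}a(n)e(nz).$$
The $h_j$ are cusp forms of weight $\kappa$. For $w=0$ this uses $\int\Psi=0$ and the fact that the $S_i$ lie in one genus. Put $\Xi=\theta_0\otimes h_0+\theta_1\otimes h_1$, and give such tensors the product inner product.

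Let $b(d)=a(d/4)(d/4)^{(1-\kappa)/2}$ when $-d$ is a negative discriminant, and $b(d)=0$ otherwise. For such $d$ and $p\nmid D$, Eichler's commutation relation ([Gr, Prop. 12.10], [BS]) reads
$$b(p^2d)+\Big(\frac{-d}p\Big)p^{-1/2}b(d)+b(d/p^2)=\lambda_\Psi(p)\,b(d).\tag{3.2}$$

Every translate $h_j|\gamma_0$ with $\gamma_0\in\mathrm{SL}_2(\mathbb Q)$ is tempered, provided its level $N$ is taken divisible by $2D$ and by the denominators of $\gamma_0$. Indeed, for $p\nmid N$ it generates an unramified representation of the metaplectic group over $\mathbb Q_p$. That representation is tempered, by (3.2) and Deligne's bound. Its spherical function at $\operatorname{diag}(p^j,p^{-j})$ is therefore at most $(2j+1)p^{-j}$ in absolute value [CHH]. Multiplying over $p\mid r$ gives (2.5).

## 4. Reduction of the proof of Theorem 3

### 4.1. The algebraic input

Let $\ell>w$ and $\nu=\ell-w/2$, so that $k=2\ell+2$.

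**Proposition 4.** *One has $\sum_{f\in\mathcal B_\ell}\mu_f(\Psi)\Phi_f=c_\ell\sum_j[\theta_j,h_j]_\nu$ with $c_\ell$ real and*
$$c_\ell^2=\frac{\pi\mathfrak m^2t_\ell}{8\mathfrak h_\nu},\qquad t_\ell=P_w(0)^2\big(1+O_w(1/\ell)\big).$$

### 4.2. The exact formula

In this subsection and the next, $\theta_1,\theta_2$ are arbitrary elementary theta series and $h_1,h_2$ are arbitrary cusp forms of weight $\kappa$. For $v\in\mathbb Q^2$ put
$$\mathcal X(v)=\lim_{T\to\infty}\frac1T\sum_{0\le t<T}\chi_1\Big(\frac{t+v_1}2\Big)\overline{\chi_2\Big(\frac{t-v_1}2\Big)}\,e(-v_2t).$$
For modulus $N$, this function is supported on $(2N)^{-1}\mathbb Z^2$, is periodic modulo $2N$, and is $O(N^3)$. Both $\mathcal X(0)$ and the mean of $\mathcal X$ per unit area equal $\frac12\langle\theta_1,\theta_2\rangle$, by (2.4) and Fourier inversion.

Let $\Lambda(s)$ be the mean of
$$y^\kappa h_1(z)\overline{h_2(z)}\cdot\pi^{-s}\Gamma(s)\sum_{v\ne0}\frac{\mathcal X(v)\,y^s}{|v_1z+v_2|^{2s}}.$$
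Riemann's theta integral continues $\Lambda$ to a function that decays rapidly in vertical strips and is holomorphic away from $s=0,1$. Its residue at $1$ is $\frac12\langle\theta_1,\theta_2\rangle\langle h_1,h_2\rangle$. Define
$$Q_\nu(s)=C(1)\,{}_3F_2\big(-2\nu,\,2\nu+2\rho,\,s+\rho-\tfrac12;\ 2\rho,\,\rho+\tfrac12;\ 1\big).$$

**Proposition 5.** *One has*
$$\big\langle[\theta_1,h_1]_\nu,[\theta_2,h_2]_\nu\big\rangle=\mathfrak n_\nu\big(\langle\theta_1,\theta_2\rangle\langle h_1,h_2\rangle+E_\nu\big),\qquad E_\nu=\frac1{2\pi i}\int_{(1/2)}\Lambda(s)Q_\nu(s)\,ds.$$

### 4.3. The analytic input

**Proposition 6.** *Suppose that $\theta_1,\theta_2$ have modulus $N$, and that $h_1,h_2$ are tempered of level $N$ with $\|h_i\|_\infty\le1$. Then*
$$\sum_{K/2\le\nu\le2K}|E_\nu|^2\ll_{\kappa,\varepsilon}N^{O(1)}K^{27/32+\varepsilon},$$
*where the exponent of $N$ is absolute.*

### 4.4. The main term

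Return to the setting of §3. For $(r,D)=1$ let
$$T(r^2)=\frac1r\sum_{ae=r^2}\ \sum_{0\le b<e}\Big[\frac1r\begin{pmatrix}a&b\\0&e\end{pmatrix}\Big],$$
acting by the slash operator, diagonally on tensors. Then $\Phi_f|T(r^2)=\lambda_f(r^2)\Phi_f$.

**Proposition 7.** *One has $\langle\Xi|T(r^2),\Xi\rangle=M(r)\|\Xi\|^2$ and*
$$\|\Xi\|^2=\frac{\Gamma(\kappa)}{(4\pi)^\kappa}\cdot\frac{8\pi\,2^{\omega(D)}L^{(D)}(\frac12,\Psi)}{\mathfrak mD\,\zeta^{(D)}(2)}.$$

### 4.5. The reduction

Put $G=\sum_f\mu_f(\Psi)\Phi_f$. We evaluate $\langle G|T(r^2),G\rangle$ by (2.3), and again by Propositions 4 and 5. This gives
$$W_\ell(r)=\zeta^{(D)}(2)\prod_{p\mid D}\Big(1+\frac1p\Big)\cdot\frac{\pi\mathfrak m^2t_\ell}4\cdot\frac{(4\pi)^\kappa}{\Gamma(\kappa)}\Big(\langle\Xi|T(r^2),\Xi\rangle+\frac1r\sum E_\nu\Big).$$
The last sum has $O(r^3)$ terms. They are attached to the pairs $(\theta_j|\gamma,h_j|\gamma)$ and $(\theta_{j'},h_{j'})$, with $\gamma$ occurring in $T(r^2)$.

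These forms do not depend on $\ell$. After a fixed rescaling they satisfy the hypotheses of Proposition 6 with $N\ll r^{O(1)}$. By Proposition 7 and the value of $\mathfrak m$, the first term equals $W\,M(r)(1+O(1/\ell))$. Theorem 3 follows. ∎

## 5. Proof of the algebraic input

Write a unit quaternion as $\alpha=\cos\vartheta+\beta$, with $\beta$ of trace zero. For a spherical harmonic $Y$ of degree $w$, put
$$(\mathcal KY)(\alpha)=\int_{S^2}P_\ell(\langle x,\alpha x\alpha^{-1}\rangle)\,Y(x)\,dx.$$
The kernel is a matrix coefficient of the representation of dimension $2\ell+1$, so $\mathcal KY$ is a spherical harmonic of degree $2\ell$ on $S^3$. The map $\mathcal K$ commutes with conjugation. Separation of variables on $S^3$ gives
$$(\mathcal KY)(\alpha)=c\,C(\cos\vartheta)\,Y(\beta)\tag{5.1}$$
with $c$ real and independent of $Y$, where $Y$ is extended homogeneously.

We compute $\|\mathcal KY\|^2/\|Y\|^2$ in two ways. By (5.1) it is $2c^2\mathfrak h_\nu/\pi$. By Schur orthogonality, $\mathcal K^*\mathcal K$ has kernel $P_\ell(\langle x,x'\rangle)^2/(2\ell+1)$, so the ratio is also $t_\ell/(2\ell+1)^2$, where
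$$t_\ell=\frac{2\ell+1}2\int_{-1}^1P_\ell^2P_w=P_w(0)^2\,\frac{2\ell+1}{2\ell+w+1}\cdot\frac{A_{\ell-w/2}}{A_{\ell+w/2}},\qquad A_n=4^{-n}\binom{2n}n .$$
The evaluation is Adams's formula, and it gives the stated asymptotic for $t_\ell$.

Now integrate (2.1) against $\Psi$, multiply by $n^\ell e(nz)$, and sum over $n$. By (3.1) and (5.1) we obtain Proposition 4, with $c_\ell=(2\ell+1)\mathfrak mc/2$. ∎

## 6. Proof of the exact formula

### 6.1. Poisson summation

Let $g_z$ be the upper triangular element of $\mathrm{SL}_2(\mathbb R)$ with positive diagonal that takes $i$ to $z$. The expression of the bracket through Maass derivatives has the form
$$y^{k/2}[\theta_i,h_i]_\nu=\sum_a\Big(y^{1/4}\sum_m\chi_i(m)\phi_a(\sqrt y\,m)e(m^2x)\Big)H_{i,a}(g_z).$$
Here the $\phi_a$ are Hermite functions, and the $H_{i,a}$ are derivatives of $h_i$, lifted to the metaplectic group.

Following [N1, §10.3], multiply the expression for $i=1$ by the conjugate of that for $i=2$. Put $v_1=m_1-m_2$ and apply Poisson summation in $m_1+m_2$. We obtain
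$$y^k[\theta_1,h_1]_\nu\overline{[\theta_2,h_2]_\nu}=\sum_v\mathcal X(v)\mathcal F(v;z),\qquad \mathcal F(v;z)=\sum_{a,a'}\mathcal W_{aa'}(vg_z)\,H_{1,a}(g_z)\overline{H_{2,a'}(g_z)},$$
where
$$\mathcal W_{aa'}(u_1,u_2)=\int\phi_a\Big(\frac{t+u_1}2\Big)\overline{\phi_{a'}\Big(\frac{t-u_1}2\Big)}\,e(u_2t)\,dt.$$

This partial Fourier transform intertwines the tensor product of the Weil representation and its conjugate with the linear action on $\mathbb R^2$. Hence replacing $z$ by $\sigma z$ in $\mathcal F$, for $\sigma\in\mathrm{SL}_2(\mathbb Z)$, has the same effect as replacing $(v,h_i)$ by $(v\sigma,h_i|\sigma)$. The average of $\mathcal F((0,c);z)$ over $x$ is
$$2y^k\sum_na_1(n)\overline{a_2(n)}\int_{\mathbb R}p(m,n)^2e^{-4\pi(m^2+n)y}e(2cm)\,dm.\tag{6.1}$$

### 6.2. The zero vector

The function $\mathcal F(0;z)$ is automorphic and rapidly decaying. Its constant term is $\sum a_1(n)\overline{a_2(n)}n^{-\kappa}\psi(ny)$, where
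$$\psi(n)=2n^\kappa\int p(m,n)^2e^{-4\pi(m^2+n)}\,dm.$$
The constant term of $y^\kappa h_1\overline{h_2}$ has the same form, with $n^\kappa e^{-4\pi n}$ in place of $\psi$. By the Rankin–Selberg method, the two means are in the ratio of the integrals of these two weights against $dn/n$.

Polar coordinates in $(m,\sqrt n)$ give $\int\psi\,dn/n=2\Gamma(k)(4\pi)^{-k}\mathfrak h_\nu$, so the ratio is $\mathfrak n_\nu$. Thus $v=0$ contributes $\frac12\mathfrak n_\nu\langle\theta_1,\theta_2\rangle\langle h_1,h_2\rangle$.

### 6.3. Unfolding

Let $a_i^\sigma(n)$ be the coefficients of $h_i|\sigma$. Averaging over $\mathrm{SL}_2(\mathbb Z)$ modulo a sufficiently small principal congruence subgroup, put
$$\mathcal C(c,n)=\frac3\pi\operatorname*{avg}_\sigma\ \mathcal X((0,c)\sigma^{-1})\,a_1^\sigma(n)\overline{a_2^\sigma(n)}.$$
Unfolding gives, for $\operatorname{Re}s>1$,
$$\Lambda(s)=\pi^{-s}\Gamma(s)\Gamma(s+\kappa-1)\sum_{c\ne0}\sum_n\mathcal C(c,n)\,|c|^{-2s}(4\pi n)^{1-\kappa-s}.\tag{6.2}$$
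The same unfolding, together with (6.1), shows that the vectors $v\neq0$ contribute $\sum\mathcal C(c,n)J(c,n)$. After integrating against $dy/y^2$ and substituting $m=\sqrt n\,u$, we find
$$J(c,n)=\frac{2\Gamma(k-1)}{(4\pi)^{k-1}}\,n^{1-\kappa}\int_{\mathbb R}C\Big(\frac u{\sqrt{1+u^2}}\Big)^2\frac{e(2c\sqrt n\,u)}{(1+u^2)^\rho}\,du.$$

Clausen's identity states that
$$C\Big(\frac u{\sqrt{1+u^2}}\Big)^2=C(1)^2\,{}_3F_2\Big(-2\nu,2\nu+2\rho,\rho;\,2\rho,\rho+\tfrac12;\,\frac1{1+u^2}\Big).$$
We integrate this finite sum termwise, using
$$\int_{\mathbb R}\frac{e(\xi u)\,du}{(1+u^2)^a}=\frac{\sqrt\pi}{\Gamma(a)}\cdot\frac1{2\pi i}\int_{(2)}\Gamma(s)\Gamma(s+a-\tfrac12)\,|\pi\xi|^{-2s}\,ds.$$
Comparison with (6.2) yields
$$\sum_{c\neq0}\sum_n\mathcal C(c,n)J(c,n)=\frac{\mathfrak n_\nu}{2\pi i}\int_{(2)}\Lambda(s)Q_\nu(s)\,ds.$$
By the Chu–Vandermonde identity, $Q_\nu(1)=C(1)\,{}_2F_1(-2\nu,2\nu+2\rho;2\rho;1)=1$. Moving the contour to $\operatorname{Re}s=\frac12$ therefore produces the other half of the main term. Proposition 5 follows. ∎

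## 7. Proof of the analytic input

### 7.1. Bessel's inequality in the weight

Put $Z(\tau)=\Lambda(\frac12+i\tau)/|\Gamma(\frac12+i\tau)\Gamma(\rho+i\tau)|$.

**Lemma 8.** *For $K\ge1$,*
$$\sum_{\nu\le2K}(\nu+1)|E_\nu|^2\ll_\kappa\int_{\mathbb R}|Z(\tau)|^2\min(1,K^2/\tau^2)\,d\tau.$$

*Proof.* The continuous Hahn polynomials $p_n(\tau;\rho,\frac12,\rho,\frac12)$ are orthogonal for the weight
$$\mathsf w(\tau)=\frac1{2\pi}\,|\Gamma(\tfrac12+i\tau)\Gamma(\rho+i\tau)|^2.$$
They have squared norm $\Gamma(n+\kappa)^2/(2n+2\rho)$ and leading coefficient $(n+2\rho)_n/n!$. By their definition, $p_{2\nu}(\tau)=(-1)^\nu(\kappa)_{2\nu}Q_\nu(\frac12+i\tau)$. See [KLS, §9.4] for these facts.

Let $\epsilon_n$ be the orthonormal functions proportional to $p_n\sqrt{\mathsf w}$. Then $|E_\nu|\asymp(\nu+1)^{-1/2}|\int Z\epsilon_{2\nu}|$. The norms and leading coefficients show that the three-term recurrence has the form
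$$\tau\epsilon_n=\beta_{n+1}\epsilon_{n+1}+\beta_n\epsilon_{n-1},\qquad \beta_n\ll n.$$
Write $Z=Z1_{|\tau|\le K}+\tau Z'$, with $Z'=\tau^{-1}Z1_{|\tau|>K}$. Apply Bessel's inequality to the first term. For the second, apply the recurrence and then Bessel's inequality to $Z'$. ∎

### 7.2. A mean square on the critical line

Let $\mathcal R(s)$ be the meromorphic continuation of $\sum_na_1(n)\overline{a_2(n)}n^{1-\kappa-s}$.

**Lemma 9.** *If $h_1,h_2$ are tempered of level $N$ with $\|h_i\|_\infty\le1$, then for $U\ge1$,*
$$\int_{U\le|\tau|\le2U}|\mathcal R(\tfrac12+i\tau)|^2\,d\tau\ll_{\kappa,\varepsilon}N^{O(1)}U^{2-5/32+\varepsilon}.$$

We first deduce Proposition 6. By (6.2), $Z$ is an average over $\sigma$ of products of two Dirichlet series, up to a factor of constant modulus. One series is $\mathcal R$ for the pair $h_i|\sigma$, which again satisfies the hypotheses of the lemma. The other is a combination of Hurwitz zeta functions at $1+2i\tau$, and is $\ll N^{O(1)}\log(2+|\tau|)$ for $|\tau|\ge1$.

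For $|\tau|\le1$, the theta integral gives $Z(\tau)\ll N^{O(1)}$. The integral in Lemma 8 is therefore $\ll N^{O(1)}K^{2-5/32+\varepsilon}$, and Proposition 6 follows.

It remains to prove Lemma 9. Interchanging $h_1$ and $h_2$ if necessary, we may assume $\tau>0$.

### 7.3. A test function

Let $H_i(g)=j(g,i)^{-\kappa}h_i(gi)$ be the lift of $h_i$ to the metaplectic group. Put
$$F(g)=H_1(g\mathsf n)\overline{H_2(g)},\qquad \mathsf n=\begin{pmatrix}1&-U\\0&1\end{pmatrix}.$$
This is a rapidly decaying function on $\Gamma(N)\backslash\mathrm{PSL}_2(\mathbb R)$, bounded by $1$. Its constant term at $\infty$ is
$$(2+iU)^{-\kappa}\sum_na_1(n)\overline{a_2(n)}\,\zeta(g)^\kappa e^{-2\pi n\zeta(g)},\qquad \zeta(g)=\frac{2+iU}{j(g,i-U)\overline{j(g,i)}},$$
where $\operatorname{Re}\zeta(g)>0$. For $o\in\mathrm{SO}(2)$ we have $\zeta(g_{iy}o)=y\zeta(o)$. The integral of the constant term against $y^{s-2}dy$ is therefore
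$$(2+iU)^{-\kappa}(2\pi)^{1-\kappa-s}\,\Gamma(s+\kappa-1)\,\mathcal R(s)\,\zeta(o)^{1-s}.\tag{7.1}$$
Up to a volume factor, the Fourier coefficients of (7.1) in $o$ are the pairings of $F$ with the Eisenstein series at $\infty$ of the various even weights. This remains true on $\operatorname{Re}s=\frac12$, by continuation.

Suppose that the lower left entry of $o$ is at most $1/(10U)$ in absolute value. Then $|\zeta(o)|\asymp U$ and $\arg\zeta(o)=\pi/2+O(1/U)$. Such $o$ have measure $\asymp1/U$. By Stirling's formula, for $s=\frac12+i\tau$ with $U\le\tau\le2U$, the squared $L^2(\mathrm{SO}(2))$-norm of (7.1) is thus $\gg U^{-2}|\mathcal R(s)|^2$.

For $n$ composed of primes $1\bmod N$, define
$$T(n)F(g)=n^{-1/2}\sum_\gamma F(\gamma g/\sqrt n),$$
where $\gamma$ runs over integral matrices of determinant $n$ congruent to $1\bmod N$, modulo $\Gamma(N)$. These operators are self-adjoint and satisfy the usual Hecke relations. On the Eisenstein series they act by $\lambda_\tau(n)=\sum_{ab=n}(a/b)^{i\tau}$.

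Let $\mathcal A$ be a real combination of these operators, with eigenvalue $\mathcal A(\tau)$. The spectral theorem, applied to $\mathcal AF$, gives
$$\int_U^{2U}|\mathcal A(\tau)\mathcal R(\tfrac12+i\tau)|^2\,d\tau\ll N^{O(1)}U^2\|\mathcal AF\|^2.\tag{7.2}$$

### 7.4. The norm of an amplifier

Let $\gamma$ and $r$ be as in (2.5), and put $u_i(g)=H_i(\gamma g)\overline{H_i(g)}$. Regrouping the four factors gives
$$\langle F(\gamma\,\cdot),F\rangle=\langle u_1(\cdot\,\mathsf n),u_2\rangle.$$
Each $u_i$ is a right $\mathrm{SO}(2)$-invariant function on a congruence quotient, bounded by $1$. Its mean is $\langle h_i|\gamma,h_i\rangle\ll r^{-1+\varepsilon}$.

By Kim–Sarnak [KS], the nonzero Laplace spectrum of every congruence quotient lies above $\frac14-(\frac7{64})^2$. The corresponding spherical functions are $O(U^{-25/32+\varepsilon})$ at $\mathsf n$. Hence
$$\langle F(\gamma\,\cdot),F\rangle\ll r^{-2+\varepsilon}+U^{-25/32+\varepsilon}.$$
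Summing over cosets, separated according to their content, gives
$$\langle T(r^2)F,F\rangle\ll(rU)^\varepsilon\big(r^{-1}+rU^{-25/32}\big).\tag{7.3}$$

Put $L=U^{5/32}$. Let $\mathcal P$ be the set of primes $p\le L$ with $p\equiv1\bmod N$, and let $P=|\mathcal P|$. If $L$ is less than a fixed power of $N$, the lemma follows from (7.2) with $\mathcal A=1$. Otherwise, Linnik's theorem [IK, Cor. 18.8] gives $P\gg L/(N^2\log L)$.

Consider any amplifier of the form
$$\mathcal A=\frac1P\sum_{p\in\mathcal P}\pm T(n_p),\qquad n_p\in\{p^2,p^4\}.\tag{7.4}$$
For $p\ne q$, the product $T(n_p)T(n_q)$ equals $T(r^2)$ with $pq\le r\le L^4$. For $p=q$, it is a sum of at most five operators $T(r^2)$ with $r\le L^4$. By (7.3),
$$\|\mathcal AF\|^2\ll U^\varepsilon\big(P^{-1}+L^4U^{-25/32}\big)\ll N^2U^{-5/32+\varepsilon}.\tag{7.5}$$

### 7.5. Few amplifiers suffice

By (7.2) and (7.5), it is enough to find $O(N^{O(1)}U^\varepsilon)$ amplifiers of the form (7.4) such that, at each $\tau\in[U,2U]$, one of them has eigenvalue $\gg1$.

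Take first $n_p=p^2$, with all signs positive. Its eigenvalue is
$$1+\frac2P\operatorname{Re}\sum_{p\in\mathcal P}p^{2i\tau}.$$
This is at least $\frac12$ outside the set $\mathcal E\subset[U,2U]$ on which $|\sum_{\mathcal P}p^{2i\tau}|\ge P/4$.

Choose a maximal $(100\log L)^{-1}$-separated subset of $\mathcal E$. Apply the discrete mean value theorem [IK, Thm. 9.4] to the seventh power of the prime sum. Since $L^7\ge U$, the subset has $\ll U^\varepsilon(L/P)^7\ll N^{14}U^\varepsilon$ points.

Let $\tau_0$ be one of these points. The identity $\lambda_{\tau_0}(p^2)^2-\lambda_{\tau_0}(p^2)-\lambda_{\tau_0}(p^4)=1$ allows us to choose $n_p$ and signs with $\pm\lambda_{\tau_0}(n_p)\ge\frac13$. Since $|\partial_\tau\lambda_\tau(n_p)|\le12\log L$, the resulting amplifier has eigenvalue at least $\frac15$ whenever $|\tau-\tau_0|\le(100\log L)^{-1}$. These intervals cover $\mathcal E$, which proves Lemma 9. ∎

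## 8. Inner products of theta lifts

### 8.1. The Rallis inner product formula

We use this formula as stated in [N1, §§12.3–12.4]. Let $\phi=\otimes\phi_v$ be a Schwartz function on $B(\mathbb A)$, even in the scalar variable. It determines a tensor of unary theta series with ternary theta lifts of $\Psi$. The squared norm of that tensor is
$$2\,\|\Psi\|^2\,\frac{L^{(S)}(\frac12,\Psi)}{\zeta^{(S)}(2)}\prod_{v\in S}I_v,\qquad I_v=\int_{PB_v^\times}\langle g\Psi_v,\Psi_v\rangle\langle\operatorname{Ad}(g)\phi_v,\phi_v\rangle\,dg.$$
Here $S$ is a large finite set of places, the $\Psi_v$ are unit vectors, and $B_v$ has its self-dual measure.

Give $PB_\infty^\times$ and the images of the local unit groups volume one. The adelic quotient then has volume $\mathfrak m$, so $\|\Psi\|^2=\mathfrak m$. Take $\phi_p$ to be the characteristic function of the maximal order. The local integrals computed in [N1] are $I_p=L_p(\frac12,\Psi)/\zeta_p(2)$ for $p\nmid D$ and $I_p=2/p$ for $p\mid D$.

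Let $x_0$ be the base point of $S^2$, and take
$$\phi_\infty(m+\beta)=(2w+1)\,|\beta|^wP_w(\langle\beta/|\beta|,x_0\rangle)\,e^{-2\pi(m^2+|\beta|^2)}.$$
The resulting tensor is $\mathfrak m\,\Xi$. The self-dual measure is four times Lebesgue measure, so Schur orthogonality gives
$$I_\infty=\frac{\|\phi_\infty\|^2}{2w+1}=4\pi\,\Gamma(\kappa)(4\pi)^{-\kappa}.$$
Multiplying these factors gives the value of $\|\Xi\|^2$ in Proposition 7.

### 8.2. Twists

This is a form of the calculation of Hecke operators on Jacobi forms in [EZ, §4]. Write the exponents of $\Xi$ as $(m^2/4,d/4)$, with $m,d\in\mathbb Z$ and $4\mid m^2+d$.

The sum over upper right entries in $T(r^2)$ imposes the condition $4e\mid m^2+d$. In terms of the new indices $(am/r,\,a^2d/r^2)$, which we again call $(m,d)$, this condition is $4a\mid m^2+d$. Among the $m$ of the appropriate parity, it holds with frequency $\mathcal N_d(a)/a$, where
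$$\mathcal N_d(a)=\#\{m\bmod2a:\ m^2\equiv-d\bmod 4a\}.$$
The old index $rm/a$ is automatically an integer when $r^2d/a^2$ is.

By (2.2) and (2.4), $\|\Xi\|^2$ is a multiple of the mean of $b(d)^2$, and $\langle\Xi|T(r^2),\Xi\rangle$ is the same multiple of the mean of $b^*(d)b(d)$, where
$$b^*(d)=r^{-1/2}\sum_{a\mid r^2}\mathcal N_d(a)\,a^{-1/2}\,b(r^2d/a^2).$$
We show that $b^*=M(r)b$. By the Chinese remainder theorem we may assume $r=p^j$.

Write $d=d_0p^{2g}$, with $-d_0$ a discriminant and $g$ maximal. Put $\delta=(\frac{-d_0}p)$, $t=p^{-1/2}$, $b_i=b(d_0p^{2i})$ and $\lambda_i=\lambda_\Psi(p^i)$, where terms of negative index are zero. By (3.2),
$$\sum_ib_ix^i=\frac{b_0(1-\delta tx)}{1-\lambda_1x+x^2},\qquad b_{g+i}+b_{g+i-2}+\dots+b_{g-i}=\lambda_ib_g\quad(0\le i\le g).\tag{8.1}$$
Counting square roots gives $\sum_i\mathcal N_d(p^i)t^ix^i=(1+tx)\,\mathsf q(x)$, where
$$\mathsf q(x)=\sum_{0\le i<g}x^{2i}+\frac{x^{2g}}{1-\delta tx}.$$
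We must prove that
$$\sum_{i\le2j}\mathcal N_d(p^i)\,t^i\,b_{g+j-i}=(\lambda_j+t\lambda_{j-1})\,b_g.$$
For $j\le g$ this follows from (8.1), on separating even and odd $i$.

For $j>g$, the left side is $u_j+tu_{j-1}$, where $u_j$ is the coefficient of $x^{g+j}$ in $\mathsf q(x)\sum b_ix^i$. That series is a polynomial of degree at most $2g$ divided by $1-\lambda_1x+x^2$. Hence $u_j=\lambda_1u_{j-1}-u_{j-2}$ for $j>g$. By (8.1), $u_j=\lambda_jb_g$ for $j=g-1$ and $j=g$, and therefore for all larger $j$. This completes the proof of Proposition 7. ∎

## 9. Removal of the harmonic weights

We now prove Theorem 1. If $L(\frac12,\Psi)=0$, then Propositions 4 and 7 give $\mu_f(\Psi)=0$ for all $f$ of degree greater than $w$. We may thus assume that $\Psi$ is admissible and $W>0$.

### 9.1. The good degrees

For $\ell\asymp K$, the representations $\operatorname{ad}f$ are distinct and cuspidal, satisfy the Ramanujan bound, and have analytic conductor $O(K^2)$. By [BTZ], their $L$-functions have altogether $O((KT)^{c(1-\sigma)})$ zeros with real part at least $\sigma$ and height at most $T$, where $c$ is absolute.

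For small absolute constants $\eta_0,\eta_1>0$, call $\ell\in[K,2K]$ *good for $\Psi$* if both of the following hold:

* $|W_\ell(r)-W\,M(r)|\le K^{-1/64}$ for all $r\le K^{\eta_1}$ prime to $D$;
* no $L(s,\operatorname{ad}f)$ with $f\in\mathcal B_\ell$ vanishes in the region $\operatorname{Re}s\ge1-\eta_0$, $|\operatorname{Im}s|\le K$.

By Theorem 3 and the density estimate, all but $O_\Psi(K^{57/64})$ degrees in $[K,2K]$ are good.

Enumerate the observables under consideration. In each dyadic range, let $\mathcal G$ consist of the degrees that are good for the first $n(K)$ of them. Since $57/64<9/10$, the complement of $\mathcal G$ has the required size if $n(K)\to\infty$ slowly enough.

### 9.2. A random model

The values $\lambda_f(r^2)$ are universal polynomials in the variables $X_p=\lambda_f(p^2)\in[-1,3]$, $p\nmid D$. These polynomials, denoted $\lambda_X(r^2)$, span the polynomial ring.

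Give $f\in\mathcal B_\ell$ probability proportional to $\iota_f\mu_f(\Psi)^2$. Along $\mathcal G$, the law of $(X_p)$ converges to a probability law satisfying $\mathbb E\lambda_X(r^2)=M(r)$. Since $M$ is multiplicative, the $X_p$ are independent under this law. Moreover,
$$\mathbb EX_p=\frac{\lambda_\Psi(p)}{\sqrt p}+\frac1p,\qquad \mathbb EX_p^2=1+O(p^{-1/2}).$$

### 9.3. The unweighted sums

Write $1/L^{(D)}(s,\operatorname{ad}f)=\sum m_f(n)n^{-s}$. Its Euler factor is
$$\Delta_p(s,X_p)=1-X_pp^{-s}+X_pp^{-2s}-p^{-3s}.$$
For good $\ell$, the zero-free region and Littlewood's argument give $1/L^{(D)}(s,\operatorname{ad}f)\ll K^\varepsilon$ for $\operatorname{Re}s\ge1-\eta_0/2$, $|\operatorname{Im}s|\le K/2$. With $Y=K^{\eta_1/4}$, a contour shift then gives
$$\iota_f^{-1}=\sum_{n\le Y^2}\frac{m_f(n)}ne^{-n/Y}+O(K^\varepsilon Y^{-\eta_0/2}).$$

Let $r\le K^{\eta_1/2}$. Each product $m_f(n)\lambda_f(r^2)$ is a signed sum of $O(K^\varepsilon)$ values $\lambda_f(r'^2)$ with $r'\le nr$. It follows that
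$$\sum_f\lambda_f(r^2)\mu_f(\Psi)^2=W\sum_n\frac{e^{-n/Y}}n\,\mathbb E\big[m_X(n)\lambda_X(r^2)\big]+O(K^{-\eta})$$
for an absolute $\eta>0$.

Since $\mathbb EX_p\ll p^{-1/2}$, the series $\sum_n\mathbb E[m_X(n)\lambda_X(r^2)]n^{-s}$ converges absolutely for $\operatorname{Re}s\ge\frac34$ and is $O(r^\varepsilon)$ there. Removing the smoothing therefore costs $O(r^\varepsilon Y^{-1/4})$. Finally,
$$\mathbb E\,\Delta_p(1,X_p)=\Big(1-\frac1{p^2}\Big)\Big(1-\frac{\lambda_\Psi(p)}{\sqrt p\,(p+1)}\Big).$$

Let $\mathbb E'$ denote expectation after tilting the law of each $X_p$ by the positive function $\Delta_p(1,X_p)=1+O(1/p)$. After decreasing $\eta$, we obtain
$$\sum_{f\in\mathcal B_\ell}\lambda_f(r^2)\mu_f(\Psi)^2=V(\Psi)\,\mathbb E'\lambda_X(r^2)+O(\ell^{-\eta})\qquad(r\le\ell^\eta,\ (r,D)=1).\tag{9.1}$$
The case $r=1$ is Theorem 1. ∎

## 10. The distribution of the fluctuations

### 10.1. Exponential moments

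In proving Theorem 2 we may assume that the variances of the observables involved are positive. Let $\mathbf P_0$ be the uniform probability measure on $\mathcal B_\ell$, and let $\mathbf P_\Psi$ be the probability measure proportional to $\mu_f(\Psi)^2$. Write $\mathbf E_0,\mathbf E_\Psi$ for the expectations, and put $\lambda_0(p)=0$.

Integrate (2.1) over $\mathbf Y$ with $n=r^2$. A nonscalar $\alpha$ contributes a constant multiple of $\sin((2\ell+1)\vartheta)/\sin\vartheta=O(r)$. Hence $\mathbf E_0\lambda_f(r^2)=1/r+O(r^3/\ell)$.

Combining this with (9.1), and decreasing $\eta$ again, we obtain for $\star\in\{0,\Psi,\Psi'\}$
$$\mathbf E_\star\lambda_f(r^2)=\mathbb E\lambda_X(r^2)+O(\ell^{-\eta})\qquad(r\le\ell^\eta,\ (r,D)=1).\tag{10.1}$$
Here the $X_p\in[-1,3]$ are independent, with laws depending on $\star$, and
$$\mathbb EX_p=\lambda_\star(p)p^{-1/2}+O(1/p),\qquad \mathbb EX_p^2=1+O(p^{-1/2}).$$

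Put $\mathcal L=\log\log\ell$ and $Y=\ell^{1/\mathcal L^2}$. From now on, sums over primes run over $p\le Y$ with $p\nmid D$.

**Lemma 10.** *Let $S(f)=\sum_pa_p\lambda_f(p^2)/\sqrt p$, with $a_p\in[-2,2]$. There is a set $\Omega\subset\mathcal B_\ell$ such that, for each $\star$,*
$$\mathbf P_\star(\mathcal B_\ell\setminus\Omega)\ll(\log\ell)^{-10},\qquad \mathbf E_\star(1_\Omega e^S)\ll\exp\sum_p\frac{a_p\lambda_\star(p)+a_p^2/2}p.$$
*If $\sum_pa_p^2/p\sim\mathcal L$, then $S/\sqrt{\mathcal L}$ is asymptotically standard normal under $\mathbf P_0$.*

*Proof.* Let $S_X$ be the corresponding sum in the model. Independence gives, for $|u|\le20$,
$$\mathbb Ee^{uS_X}\asymp\exp\sum_p\frac{ua_p\lambda_\star(p)+u^2a_p^2/2}p.$$
In particular, $\mathbb Ee^{20|S_X|}\ll e^{880\mathcal L}$ and $\mathbb Ee^{S_X}\gg e^{-2\mathcal L}$.

Put $J=2\lceil1000\mathcal L\rceil$. For $j\le J$, the power $S^j$ is a combination of values $\lambda_f(r^2)$ with $r\le Y^J=\ell^{o(1)}$. Its coefficients have total size at most $(6Y)^J=\ell^{o(1)}$. By (10.1),
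$$\mathbf E_\star S^j=\mathbb ES_X^j+O(\ell^{-\eta/2}).$$
The normal limit follows by the method of moments.

Let $\Omega=\{f:|S(f)|\le J/10\}$. Its complement has probability at most
$$(10/J)^J\,\mathbf E_\star S^J\ll2^{-J}\,\mathbb Ee^{20|S_X|}+\ell^{-\eta/2}\ll e^{-500\mathcal L}.$$
On $\Omega$ we have $e^S\le2\sum_{j\le J}S^j/j!$. This polynomial is positive on all of $\mathbb R$, because $J$ is even. Its expectation is at most
$$\mathbb Ee^{S_X}+2^{-J}\,\mathbb Ee^{2|S_X|}+O(\ell^{-\eta/2})\ll\mathbb Ee^{S_X},$$
as required. ∎

### 10.2. Proof of Theorem 2

Let $S_\Psi$ be the sum in Lemma 10 with $a_p=\lambda_\Psi(p)$. Rankin–Selberg theory gives
$$\sigma^2:=\sum_p\frac{\lambda_\Psi(p)^2}p=\mathcal L+O(\log\mathcal L),\qquad \sum_p\frac{\lambda_\Psi(p)\lambda_{\Psi'}(p)}p=O(1).$$
In each part we restrict to the intersection of the relevant sets $\Omega$. The complement has negligible proportion, and by Hölder's inequality it contributes $O((\log\ell)^{-10})$ in parts 1 and 3.

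*Part 1.* Put $t=q/2$ and $u=1-t$, and write
$$(\ell\mu_f(\Psi)^2)^t=\big(\ell\mu_f(\Psi)^2e^{-uS_\Psi}\big)^t\,\big(e^{tS_\Psi}\big)^u.$$
Apply Hölder's inequality. Then use Lemma 10, with $\star=\Psi$ for the first factor and $\star=0$ for the second. The mean is
$$\ll\exp\Big(t\big(-u+\tfrac{u^2}2\big)\sigma^2+\tfrac{ut^2}2\sigma^2\Big)=e^{-tu\sigma^2/2}=e^{q(q-2)\sigma^2/8}.$$

*Part 2.* Lemma 10 gives $\sum_{f\in\Omega}\mu_f(\Psi)^2e^{-S_\Psi(f)}\ll e^{-\sigma^2/2}$. By Markov's inequality, all but $o(\ell)$ of the $f$ satisfy
$$\log\big|\sqrt\ell\,\mu_f(\Psi)\big|\le\tfrac12S_\Psi(f)-\tfrac14\mathcal L+O(\log\mathcal L).$$
The claim follows from the normal limit for $S_\Psi$.

*Part 3.* Put $S=\frac12(S_\Psi-S_{\Psi'})$. On the relevant set, Lemma 10 bounds both $\sum\mu_f(\Psi)^2e^{-S}$ and $\sum\mu_f(\Psi')^2e^{S}$ by $\exp(-\mathcal L/4+O(\log\mathcal L))$. The Cauchy–Schwarz inequality completes the proof. ∎

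## References

[BB] V. Blomer, F. Brumley, *Simultaneous equidistribution of toric periods and fractional moments of $L$-functions*, J. Eur. Math. Soc. 26 (2024).

[BLL] S. Brooks, E. Le Masson, E. Lindenstrauss, *Quantum ergodicity and averaging operators on the sphere*, IMRN (2016).

[BR] J. Bernstein, A. Reznikov, *Estimates of automorphic functions*, Mosc. Math. J. 4 (2004).

[BS] S. Böcherer, R. Schulze-Pillot, *Vector valued theta series and Waldspurger's theorem*, Abh. Math. Sem. Univ. Hamburg 64 (1994).

[BSS] S. Böcherer, P. Sarnak, R. Schulze-Pillot, *Arithmetic and equidistribution of measures on the sphere*, Comm. Math. Phys. 242 (2003).

[BTZ] F. Brumley, J. Thorner, A. Zaman, *Zeros of Rankin–Selberg $L$-functions at the edge of the critical strip*, J. Eur. Math. Soc. 24 (2022).

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. Reine Angew. Math. 387 (1988).

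[E+] B. Eckhardt, S. Fishman, J. Keating, O. Agam, J. Main, K. Müller, *Approach to ergodicity in quantum wave functions*, Phys. Rev. E 52 (1995).

[Ei] M. Eichler, *The basis problem for modular forms and the traces of the Hecke operators*, Lecture Notes in Math. 320 (1973).

[EZ] M. Eichler, D. Zagier, *The theory of Jacobi forms*, Birkhäuser, 1985.

[FP] M. Feingold, A. Peres, *Distribution of matrix elements of chaotic systems*, Phys. Rev. A 34 (1986).

[GKSS] R. Gopakumar, A. Kaviraj, K. Sen, A. Sinha, *A Mellin space approach to the conformal bootstrap*, arXiv:1611.08407.

[Gr] B. Gross, *Heights and the special values of $L$-series*, CMS Conf. Proc. 7 (1987).

[HL] B. Huang, S. Lester, *Quantum variance for dihedral Maass forms*, arXiv:2007.02055.

[IK] H. Iwaniec, E. Kowalski, *Analytic number theory*, AMS, 2004.

[J] J. Jung, *Quantitative quantum ergodicity and the nodal domains of Hecke–Maass cusp forms*, Comm. Math. Phys. 348 (2016).

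[KLS] R. Koekoek, P. Lesky, R. Swarttouw, *Hypergeometric orthogonal polynomials and their $q$-analogues*, Springer, 2010.

[KMP] P. Kravchuk, D. Mazáč, S. Pal, *Automorphic spectra and the conformal bootstrap*, arXiv:2111.12716.

[KS] H. Kim, P. Sarnak, *Refined estimates towards the Ramanujan and Selberg conjectures*, appendix in J. Amer. Math. Soc. 16 (2003).

[KY] R. Khan, M. Young, *Moments and hybrid subconvexity for symmetric-square $L$-functions*, J. Inst. Math. Jussieu 22 (2023).

[LS1] W. Luo, P. Sarnak, *Mass equidistribution for Hecke eigenforms*, Comm. Pure Appl. Math. 56 (2003).

[LS2] W. Luo, P. Sarnak, *Quantum variance for Hecke eigenforms*, Ann. Sci. Éc. Norm. Supér. 37 (2004).

[MV] P. Michel, A. Venkatesh, *The subconvexity problem for $\mathrm{GL}_2$*, Publ. Math. IHÉS 111 (2010).

[N1] P. Nelson, *Quantum variance on quaternion algebras, I*, arXiv:1601.02526.

[N2] P. Nelson, *Quantum variance on quaternion algebras, II* and *III*, preprints (2017, 2019).

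[N3] P. Nelson, *The spectral decomposition of $|\theta|^2$*, Math. Z. 298 (2021).

[RS] M. Radziwiłł, K. Soundararajan, *Moments and distribution of central $L$-values of quadratic twists of elliptic curves*, Invent. Math. 202 (2015).

[SZ] P. Sarnak, P. Zhao, *The quantum variance of the modular surface*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[V1] A. Venkatesh, *"Beyond endoscopy" and special forms on $\mathrm{GL}(2)$*, J. Reine Angew. Math. 577 (2004).

[V2] A. Venkatesh, *Sparse equidistribution problems, period bounds and subconvexity*, Ann. of Math. 172 (2010).

[WWZ] H. Wang, X. Wang, T. Zhu, *Shifted convolution sums and quantitative quantum ergodicity in short spectral intervals*, arXiv:2612.42146.

[Zh] P. Zhao, *Quantum variance of Maass–Hecke cusp forms*, Comm. Math. Phys. 297 (2010).
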